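\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Small bundles on moduli of curves and actions on manifolds]{Small bundles on the moduli stack of curves and actions of mapping class groups on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
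\subjclass[2020]{14H10, 57K20, 57S25}

\begin{abstract}
We study how automorphisms of curves can act on bundles with small fibres over the moduli stack $\M_g$. We first prove that, on a vector bundle of rank $r$, all automorphisms of a given prime order $p<g/(3r)$ act as they do on one fixed direct sum of line bundles. We then replace vector spaces by manifolds, and prove that for $g\geq 6n$ the mapping class group of genus $g$ has no non-trivial action by homeomorphisms homotopic to the identity on any compact connected $n$-manifold. The bounds on the rank and on the dimension have the best possible order of growth in $g$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The moduli stack $\M_g$ of smooth complex curves of genus $g$ is the quotient of Teichm\"uller space by the mapping class group $\Gamma_g$. We assume throughout that $g\geq3$. Apart from line bundles, the smallest familiar objects over $\M_g$ all come from the first cohomology of the curve. They are the Hodge bundle, of rank $g$, the symplectic representation of $\Gamma_g$, of dimension $2g$, and the induced action of $\Gamma_g$ on the sphere $S^{2g-1}$. It is natural to ask whether anything substantially smaller exists. For actions on manifolds this is the counterpart, for mapping class groups, of the topological Zimmer problem for lattices.

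For linear representations the answer is known: after work of Franks--Handel \cite{FH}, Korkmaz \cite{Kor} proved that complex representations of $\Gamma_g$ of dimension less than $2g$ are trivial. Much less is known about actions. Actions on the circle were studied by Parwani \cite{Par}, and actions on the $2$-sphere and on the torus in \cite{FH}. The closest result that we know is due to Chen--Lanier \cite{CL}. Using finite subgroups, they show that $\Gamma_g$ acts trivially on $S^2$ and $S^3$, and that for each $n$ only finitely many of the groups $\Gamma_g$ act non-trivially on $S^n$.

For automorphism groups of free groups and for integral symplectic groups there are linear lower bounds on the dimension, for spheres and for certain other classes of manifolds: see Bridson--Vogtmann \cite{BV}, Zimmermann \cite{Zim} and Ye \cite{Ye}. They come from finite subgroups of large rank, and no finite subgroup of $\Gamma_g$ can play that role. Indeed, such a subgroup $G$ has order at most $84(g-1)$. A suitable sum of at most $\log_2|G|$ irreducible representations is faithful, so $G$ acts faithfully and linearly on a sphere of dimension $O(\sqrt g\log g)$.

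In this paper we obtain linear bounds, both for vector bundles that need not be flat and for actions on manifolds of arbitrary topology. Theorem \ref{bundles} says that if $V$ is a vector bundle of rank $r$ on $\M_g$, and $p$ is a prime with $3pr<g$, then all automorphisms of order $p$ act on $V$ as they do on one sum of powers of the determinant of the Hodge bundle. Theorem \ref{actions} concerns a connected $n$-manifold $M$ whose mod $2$ homology is finite-dimensional. It says that \emph{if $g\geq6n$, every action of $\Gamma_g$ on $M$ by homeomorphisms that is trivial on mod $2$ homology is trivial}. Consequently, the least dimension $n(g)$ of a closed connected manifold $M$ with a non-trivial homomorphism $\Gamma_g\to\Homeo_0(M)$ satisfies
$$
g/6<n(g)\leq 2g-1.
$$

The method is to compare all the twisted sectors of a given prime order at once, inside the infinite loop space of the Madsen--Weiss theorem. There they can be added. Sums of many copies of one sector behave, in low cohomological degree, like elementary abelian subgroups of arbitrarily large rank with a large symmetry group, and these replace the finite subgroups that $\Gamma_g$ lacks. Cyclic actions on surfaces were used to study this infinite loop space in \cite{MT} and \cite{GMT}. That infinite loop spaces have few maps to finite-dimensional objects is a familiar theme in homotopy theory (see \cite{McG}); here we need a form of it that holds in a finite range of degrees. Our cohomological treatment of fixed points adapts ideas of Quillen \cite{Qui}, Carlsson \cite{Car} and Dwyer--Wilkerson \cite{DW}.

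We determine orders of growth and not exact thresholds. In particular we do not know whether $n(g)=2g-1$. Some hypothesis on the action on homology is unavoidable, because every finite quotient of $\Gamma_g$ acts faithfully on a closed surface.

\subsection{Outline of the results}

In \underline{Section \ref{sectors}} we attach a stable class to each twisted sector of prime order, and show in Lemma \ref{linear} that it is a linear function of the discrete datum of the sector. We then introduce functions of bounded type on stable classes. By Propositions \ref{determinant} and \ref{invariance}, such a function sees nothing of an automorphism except its determinant on holomorphic differentials.

In \underline{Section \ref{vector}} we show that the Chern classes of a bundle of small rank define a function of bounded type. This gives Theorem \ref{bundles}, and in Corollary \ref{quotient} a lower bound for presentations of $\M_g$ as a quotient stack.

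In \underline{Section \ref{manifolds}} we do the same for the existence of fixed points (Theorem \ref{fixed}). We apply this to the space of pairs of distinct points of a manifold to prove Theorem \ref{actions}. Corollaries \ref{homeo}, \ref{betti} and \ref{spheres} give the bound on $n(g)$, remove the homological hypothesis for manifolds with small Betti numbers, and improve the constant for spheres.

\underline{Appendix \ref{app}} contains the result on equivariant cohomology that is needed in Section \ref{manifolds}.

\section{The twisted sectors of prime order}\label{sectors}

\subsection{Definition of the discrete data}

In this section we fix a prime $p$, and we write $\zeta=e^{2\pi i/p}$. It is convenient to let the genus vary and to allow disconnected surfaces.

\begin{definition}
A \emph{$p$-surface} is a non-empty closed oriented smooth surface $S$, together with an orientation-preserving diffeomorphism $\sigma$ that satisfies $\sigma^p=1$ and has finitely many fixed points. Its \emph{discrete datum} is
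$$
\tau(S,\sigma):=(\chi(S),d_1,\ldots,d_{p-1})\in\Z^p,
$$
where $d_j$ is the number of fixed points with rotation angle $2\pi j/p$. We denote by $\Lambda\subset\Z^p$ the subgroup generated by all discrete data.
\end{definition}

\noindent The discrete datum is additive under disjoint union.

\begin{proposition}[See \cite{Nie}]\label{nielsen}
Two connected $p$-surfaces of genus at least $2$ with the same discrete datum are related by an equivariant orientation-preserving diffeomorphism.
\end{proposition}

\noindent In algebraic language, the discrete data index the \emph{twisted sectors} of order $p$ of $\M_g$, that is, the connected components of the moduli stack of curves with an automorphism of order $p$ (see \cite{Cor} and \cite[Section 2]{Pag}).

Choose an invariant complex structure on a $p$-surface, and define $\delta(S,\sigma)\in\Z/p$ by
$$
\zeta^{\delta(S,\sigma)}=\det\big(\sigma\,|\,H^0(S,\omega_S)\big)\big/\det\big(\sigma\,|\,H^1(S,\omega_S)\big).
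$$
The denominator is $1$ when $S$ is connected. By the Riemann--Roch and holomorphic Lefschetz formulas, the character of $H^0(\omega_S)-H^1(\omega_S)$ is a linear function of the discrete datum. Hence $\delta$ defines a homomorphism $\Lambda\to\Z/p$.

\begin{remark}\label{involution}
An involution of a curve of genus $g$ with quotient of genus $h$ has $2g+2-4h$ fixed points, and $\delta\equiv g-h \pmod 2$. Taking $h\in\{1,2\}$ of the same parity as $g$, we see that in every genus $g\geq3$ there is a non-hyperelliptic involution with $\delta=0$.
\end{remark}

\subsection{The stable class of a twisted sector}

Let $X:=\Omega^\infty_0MTSO(2)$ be the identity component of the infinite loop space of Madsen--Tillmann \cite{MT}. Let $W$ be a bundle of closed oriented surfaces over a connected CW complex $Y$. The Pontryagin--Thom construction, followed by translation into the identity component, gives an element $\alpha(W)$ of the abelian group $[Y,X]$. It is natural in $Y$ and additive under fibrewise disjoint union.

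We also need its behaviour under cutting and pasting. Let $W,W',U,U'$ be bundles of compact oriented surfaces, such that the boundaries of $W$ and $W'$ are identified with one bundle of oriented $1$-manifolds, and those of $U$ and $U'$ with its opposite. Then
\begin{equation}\label{cut}
\alpha(W\cup U')-\alpha(W\cup U)=\alpha(W'\cup U')-\alpha(W'\cup U).
\end{equation}
Indeed, by \cite{GMTW} the space $\Omega^\infty MTSO(2)$ is the loop space of the classifying space of the oriented cobordism category. The Pontryagin--Thom class of a bundle is the family of loops obtained by viewing its fibres as morphisms $\emptyset\to\emptyset$. The loops of $W\cup U$ are homotopic to the paths of $W$ followed by the paths of $U$. So both sides of \eqref{cut} are represented by the paths of $U$, reversed, followed by those of $U'$.

By \cite{EE}, the space $B\Gamma_g$ carries the universal bundle of oriented surfaces of genus $g$. We denote its class by $\alpha_g:B\Gamma_g\to X$.

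\begin{theorem}[See \cite{MW}, and \cite{Har,Bol,RW} for the range]\label{MWthm}
The map $\alpha_g$ induces an isomorphism on integral homology in all degrees $i$ such that $3i\leq2g-2$.
\end{theorem}

\noindent The same then holds for homology and cohomology with coefficients in $\F_p$. The group $\Gamma_g$ is perfect \cite{Pow} and $\pi_1(X)$ is abelian, so $X$ is simply connected.

\begin{definition}
We put $B:=B(\Z/p)$ and $A:=[B,X]$. The \emph{stable class} $\alpha(S,\sigma)\in A$ of a $p$-surface is the class of the associated surface bundle over $B$.
\end{definition}

\noindent For an automorphism $\sigma$ of a curve of genus $g$, this is the composite of $\alpha_g$ with the map $B\to B\Gamma_g$ defined by $\sigma$.

\begin{lemma}\label{linear}
The stable class depends only on the discrete datum, and defines a homomorphism $\alpha:\Lambda\to A$.
\end{lemma}

\begin{proof}
Choose two discs in a $p$-surface whose $2p$ translates are pairwise disjoint. Remove all the translates, and attach equivariantly $p$ tubes, one of which joins the boundaries of the two chosen discs. This operation replaces $\Z/p\times(D^2\sqcup D^2)$ by $\Z/p\times(S^1\times[0,1])$. It lowers $\chi$ by $2p$ and preserves the $d_j$. By \eqref{cut}, it changes the stable class by an element of $A$ that does not depend on the surface or on the discs.

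Given two $p$-surfaces with the same datum, we can make both connected and of genus at least $2$ by the same number of operations. The results have the same stable class by Proposition \ref{nielsen}, hence so did the original surfaces. An additive function on a subsemigroup of $\Z^p$ extends to the subgroup that it generates.
\end{proof}

\begin{notation}
The letter $E$ always denotes a finite-dimensional $\F_p$-vector space. Given $f:BE\to X$ and $v\in E$, we write $f_v\in A$ for the pull-back of $f$ along the homomorphism $\Z/p\to E$ that sends $1$ to $v$. Thus $f_0=0$. Given also $f':BE'\to X$, the sum of the two pull-backs to $B(E\times E')$ is denoted by $f\boxplus f'$. It satisfies $(f\boxplus f')_{(v,v')}=f_v+f'_{v'}$.

We let $R\subset A$ be the subgroup generated by the elements
$$
f_v+f_w-f_{v+w},
$$
for all $E$, $f$, $v$ and $w$. Taking $E=\Z/p$ shows that $a_k\equiv ka \pmod R$ for all $a\in A$ and $k\in\Z$. In particular $pA\subset R$.
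\end{notation}

\begin{proposition}\label{determinant}
There is an element $b\in A$ such that $\alpha(S,\sigma)\equiv\delta(S,\sigma)\,b \pmod R$ for every connected $p$-surface.
\end{proposition}

\begin{proof}
Suppose first that $p=2$. Let $a$ be the stable class of the involution $z\mapsto-z$ of $\mathbb P^1$, whose datum is $(2,2)$. Let $b$ be the stable class of an elliptic involution, whose datum is $(0,4)$. An involution in genus $g$ with quotient of genus $h$ has datum
$$
(2-2g,\ 2g+2-4h)=(1-g)\cdot(2,2)+(g-h)\cdot(0,4),
$$
so its stable class is $(1-g)a+(g-h)b$. The action of the Klein four-group $E$ on $\mathbb P^1$ gives a map $f:BE\to X$ with $f_v=a$ for all three non-zero $v$. Hence $a=a+a-a\in R$, and we conclude by Remark \ref{involution}.

Now let $p$ be odd, and let $k$ be a primitive root modulo $p$. Replacing $\sigma$ by $\sigma^k$ permutes the $d_j$ cyclically and defines an automorphism $\gamma$ of $\Lambda$. For $u\in\Lambda$ we have $\alpha(\gamma u)\equiv k\alpha(u)\pmod R$ and $\delta(\gamma u)=k\delta(u)$. So both $\delta$ and the reduction of $\alpha$ modulo $R$ factor through
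$$
\overline\Lambda:=\Lambda\big/\big(p\Lambda+(\gamma-k)\Lambda\big).
$$
The characteristic polynomial of $\gamma$ divides $(T-1)(T^{p-1}-1)$, which has $k$ as a simple root modulo $p$. Therefore $\dim\overline\Lambda\leq1$. The automorphism $x\mapsto\zeta x$ of the curve $y^2=x^p-1$ has $\delta=\pm(1+2+\cdots+\frac{p-1}2)=\pm\frac{p^2-1}8$, which is not zero modulo $p$. So $\delta:\overline\Lambda\to\Z/p$ is an isomorphism, and we can take $b=\alpha(u)$ for any $u$ with $\delta(u)=1$.
\end{proof}

\subsection{Functions of bounded type}

We now isolate the property that will be shared by the invariants of the next two sections.

\begin{definition}
A function $\varphi$ from $A$ to a set is of \emph{bounded type} if there is an integer $D$ with the following property. For every $E$ and every $f:BE\to X$, the function $v\mapsto\varphi(f_v)$ is invariant under translation by some subgroup of $E$ of index at most $D$.
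\end{definition}

\begin{proposition}\label{invariance}
A function of bounded type is constant on the cosets of $R$. In particular, for connected $p$-surfaces, $\varphi(\alpha(S,\sigma))$ depends only on $\delta(S,\sigma)$.
\end{proposition}

\begin{proof}
Let $a\in A$, $f:BE\to X$ and $v,w\in E$. It is enough to prove that
\begin{equation}\label{goal}
\varphi(a+f_v+f_w)=\varphi(a+f_{v+w}).
\end{equation}
Put $E'=\Z/p\times E$ and $f'=a\boxplus f$, and choose $s>\max(D,2)$. Consider the function
$$
\Phi(u_1,\ldots,u_s):=\varphi(f'_{u_1}+\cdots+f'_{u_s})
$$
on $(E')^s$, and let $P$ be the group of all translations that preserve it. The definition of bounded type, applied to $f'\boxplus\cdots\boxplus f'$, shows that $P$ has index at most $D$. As $\Phi$ is symmetric, $P$ is stable under the symmetric group $S_s$.

The annihilator of $P$ is thus an $S_s$-stable set of at most $D$ tuples $(\ell_1,\ldots,\ell_s)$ of linear forms on $E'$. A non-constant tuple has an orbit with at least $s>D$ elements, so all these tuples are constant. It follows that $P$ contains every $(u_1,\ldots,u_s)$ with sum zero. Hence $\Phi$ takes the same value at
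$$
\big((1,0),(0,v),(0,w),0,\ldots,0\big)\quad\text{and}\quad\big((1,0),(0,v+w),0,\ldots,0\big),
$$
which is \eqref{goal}. The last assertion follows from Proposition \ref{determinant}.
\end{proof}

In both applications, boundedness comes from the following result of Serre.

\begin{proposition}[See \cite{Ser}]\label{serre}
Let $I\subset\F_p[x_1,\ldots,x_s]$ be a homogeneous ideal that is stable under the ring endomorphism $x_i\mapsto x_i+x_i^p$. Then the zero locus of $I$ in $\overline{\F}_p^{\,s}$ is a union of linear subspaces defined over $\F_p$.
\end{proposition}

\noindent Recall that $H^*(BE,\F_p)$, modulo its nilpotent elements, is the polynomial ring on the dual of $E$. The generators have degree $2$ if $p$ is odd and degree $1$ if $p=2$. The endomorphism above is induced by the total Steenrod operation $\mathcal P$, where $\mathcal P=\sum\Sq^i$ if $p=2$.

\section{Vector bundles of small rank}\label{vector}

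In this section a vector bundle on $\M_g$ is a $\Gamma_g$-equivariant complex topological vector bundle on Teichm\"uller space. Algebraic vector bundles on the stack are examples. The automorphisms of a curve act on the corresponding fibre. On the determinant $\lambda$ of the Hodge bundle, an automorphism $\sigma$ of order $p$ of a curve $C$ acts as $\zeta^{\delta(C,\sigma)}$.

\begin{theorem}\label{bundles}
Let $V$ be a vector bundle of rank $r$ on $\M_g$, and let $p$ be a prime with $3pr<g$. Then there are integers $a_1,\ldots,a_r$ such that every automorphism of order $p$ of every curve of genus $g$ has the same eigenvalues, with multiplicities, on $V$ and on $\lambda^{a_1}\oplus\cdots\oplus\lambda^{a_r}$.
\end{theorem}

\begin{proof}
We use coefficients in $\F_p$. Since Teichm\"uller space is contractible, $V$ has Chern classes $c_i\in H^{2i}(B\Gamma_g)$. By Theorem \ref{MWthm}, $\alpha_g^*$ is an isomorphism in degrees at most $2pr$. Let $u_i\in H^{2i}(X)$ correspond to $c_i$, and define
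$$
\varphi(a):=a^*(1+u_1+\cdots+u_r)\in H^*(B).
$$

We claim that $\varphi$ is of bounded type. Let $t\in H^2(B)$ be the first Chern class of the character $1\mapsto\zeta$. On $B\Gamma_g\times B$ the splitting principle gives
$$
\mathcal P\Big(\sum_i c_it^{r-i}\Big)=\Big(\sum_i c_it^{r-i}\Big)\prod_{j=1}^r\big(1+(t+z_j)^{p-1}\big),
$$
where the $z_j$ are the Chern roots of $V$. The last product is a polynomial in $t$ and the $c_i$, and all terms of the identity have degree at most $2pr$. So the same identity holds on $X\times B$, with $u_i$ in place of $c_i$.

Given $f:BE\to X$, let $Q$ be the image of $\sum f^*(u_i)t^{r-i}$ in $H^*(BE\times B)$ modulo nilpotents. It is a non-zero homogeneous polynomial on $E\times\Z/p$, of degree $r$ if $p$ is odd and $2r$ if $p=2$. We have just seen that $Q$ divides $\mathcal P(Q)$. By Proposition \ref{serre}, $Q$ is a product of at most $2r$ linear forms with coefficients in $\F_p$. The class $\varphi(f_v)$ is determined by the pull-back of $Q$ along the map $\Z/p\times\Z/p\to E\times\Z/p$ given by $v$ and the identity. Hence it depends only on the values of these forms at $(v,0)$. This proves the claim, with $D=p^{2r}$.

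Let $b$ be as in Proposition \ref{determinant}. The factorization of $Q$ for $f=b$ shows that $\varphi(b)=\prod_{j=1}^r(1+a_jt)$ for some integers $a_j$. When $p=2$ it first gives $\varphi(b)=(1+x)^m$, where $x^2=t$ and $m\leq2r$, and $m$ is even because $\varphi(b)$ has no term of degree $1$.

Finally, let $\sigma$ be an automorphism of order $p$ of a curve $C$ of genus $g$, and put $k=\delta(C,\sigma)$. Then $\alpha(C,\sigma)\equiv kb\equiv b_k\pmod R$. If $\zeta^{w_1},\ldots,\zeta^{w_r}$ are the eigenvalues of $\sigma$ on $V$, Proposition \ref{invariance} gives
$$
\prod_j(1+w_jt)=\varphi(\alpha(C,\sigma))=\varphi(b_k)=\prod_j(1+ka_jt).
$$
By unique factorization in $\F_p[t]$, the $w_j$ agree with the $ka_j$ modulo $p$, up to order.
\end{proof}

\begin{remark}
The conclusion fails for the Hodge bundle, which has rank $g$. The involutions with quotients of genus $0$ and $2$ have the same $\delta$, but their invariant subspaces have dimensions $0$ and $2$.
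\end{remark}

\begin{corollary}\label{quotient}
Let $r$ be the least integer such that $\M_g\cong[Y/G]$ for some algebraic space $Y$ and some algebraic subgroup $G\subset\GL_r$. Then $g/6\leq r\leq g$.
\end{corollary}

\begin{proof}
Such a presentation gives a vector bundle of rank $r$ on which all automorphism groups act faithfully. If $6r<g$, the involution of Remark \ref{involution} acts trivially on it by Theorem \ref{bundles}. The frame bundle of the Hodge bundle gives the upper bound.
\end{proof}

\section{Actions on manifolds}\label{manifolds}

From now on $p=2$, all coefficients are in $\F_2$, and $x$ is the generator of $H^1(B)$. Manifolds are topological, Hausdorff, second countable and non-empty. They have no boundary unless we say otherwise. Actions are by homeomorphisms.

\subsection{Fixed points of involutions}

We first recall that the existence of a fixed point can be read off in a single cohomological degree.

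\begin{lemma}\label{criterion}
Let $\Z/2$ act on a manifold $Z$ with $H^i(Z)=0$ for $i>d$, and let $T\to B$ be the Borel construction. Then there is a fixed point if and only if $x^{d+1}\neq0$ in $H^*(T)$.
\end{lemma}

\begin{proof}
A fixed point gives a section of $T\to B$. If there is none, then $T$ is weakly equivalent to the quotient manifold, so $x$ is nilpotent in $H^*(T)$. By the Gysin sequence, multiplication by $x$ is injective on $H^i(T)$ for $i>d$. Hence $x^{d+1}=0$.
\end{proof}

\begin{theorem}\label{fixed}
Let $d\geq1$ and $g\geq3d+3$, and let $\Gamma_g\times\Z/2$ act on a manifold $Z$. Suppose that $H^*(Z)$ is finite-dimensional, that it vanishes in degrees greater than $d$, and that $\Gamma_g$ acts trivially on it. Let $\sigma\in\Gamma_g$ be an involution with $\delta=0$, and let $c\in\Z/2$. Then $(\sigma,c)$ has a fixed point on $Z$ if and only if $(1,c)$ has one.
\end{theorem}

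\begin{proof}
Let $T\to B\Gamma_g\times B$ be the Borel construction, and let $q:T\to X\times B$ be its composite with $\alpha_g\times1$.

We begin with the homotopy fibre $Z'$ of $q$. There is a fibration sequence $Z\to Z'\to F$, where $F$ is the homotopy fibre of $\alpha_g$. By Theorem \ref{MWthm}, $H_i(X,B\Gamma_g)=0$ for $i\leq2d+1$. Since $X$ is simply connected, the relative Serre spectral sequence gives $\widetilde H_i(F)=0$ for $i\leq2d$. The group $\pi_1(F)$ acts on $H^*(Z)$ through $\Gamma_g$, hence trivially. So in the cohomology spectral sequence of $Z'\to F$ we have $E_2^{i,j}=0$ whenever $0<i\leq2d$ or $j>d$. As $d+1\leq2d$, all differentials leaving the column $i=0$ vanish. Therefore
\begin{equation}\label{gap}
H^i(Z')\longrightarrow H^i(Z)\quad\text{is an isomorphism for } i\leq2d.
\end{equation}

For $a\in A$, let $T_a\to B$ be the homotopy pull-back of $q$ along the map $B\to X\times B$ whose components are $a$ and the map defined by $c$. Put $\varphi(a)=1$ if $x^{d+1}\neq0$ in $H^*(T_a)$, and $\varphi(a)=0$ otherwise. Given $f:BE\to X$, the pull-back of $q$ along $f\times1$ is a fibration over $B(E\times\Z/2)$ with fibre $Z'$. By \eqref{gap} it satisfies the hypotheses of Proposition \ref{support}, with $m=\dim H^*(Z)$. That proposition provides a subgroup of index at most $D(m,d)$ in $E\times\Z/2$, whose intersection with $E$ preserves the function $v\mapsto\varphi(f_v)$. So $\varphi$ is of bounded type.

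Next suppose that $a$ is the composite of $\alpha_g$ with the map $B\to B\Gamma_g$ defined by an element $\rho$ with $\rho^2=1$. Let $T'\to B$ be the Borel construction for the action of $(\rho,c)$ on $Z$. There is a map $T'\to T_a$ over $B$, which on fibres is the map $Z\to Z'$. By \eqref{gap} we have $H^i(Z',Z)=0$ for $i\leq2d$, and hence $H^i(T_a,T')=0$ in the same range. In particular $H^{d+1}(T_a)\to H^{d+1}(T')$ is injective. By Lemma \ref{criterion}, $\varphi(a)=1$ if and only if $(\rho,c)$ has a fixed point.

For $\rho=1$ the class $a$ is zero. For $\rho=\sigma$ it lies in $R$, by Proposition \ref{determinant}. We conclude by Proposition \ref{invariance}.
\end{proof}

\subsection{Triviality of actions in low dimension}

The extra factor $\Z/2$ in Theorem \ref{fixed} allows us to express the triviality of an involution as the absence of fixed points.

\begin{theorem}\label{actions}
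Let $M$ be a connected manifold of dimension $n\geq1$, possibly with boundary, such that $H_*(M,\F_2)$ is finite-dimensional. If $g\geq6n$, every action of $\Gamma_g$ on $M$ that is trivial on $H_*(M,\F_2)$ is trivial.
\end{theorem}

\begin{proof}
We may replace $M$ by its interior. Let $Z$ be the complement of the diagonal in $M\times M$. The group $\Gamma_g$ acts diagonally on $Z$, and commutes with the exchange $\iota$ of the two factors.

We check the hypotheses of Theorem \ref{fixed} with $d=2n-1$, for which $3d+3=6n$. The $2n$-manifold $Z$ has no compact component, so $H^i(Z)=0$ for $i>d$. There is an equivariant exact sequence
\begin{equation}\label{pairs}
H_c^{i-1}(M)\longrightarrow H_c^i(Z)\longrightarrow H_c^i(M\times M)\longrightarrow H_c^i(M).
\end{equation}
By Poincar\'e duality and the K\"unneth formula, $H^*_c(M)$ and $H^*_c(M\times M)$ are finite-dimensional, with trivial action of $\Gamma_g$. So $H_c^*(Z)$ is finite-dimensional, and it is an extension of two trivial representations. The group $\Gamma_g$ acts on it through an abelian quotient, hence trivially. By duality the same holds for $H^*(Z)$.

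Let $\sigma$ be a non-hyperelliptic involution with $\delta=0$, as in Remark \ref{involution}. Since $\iota$ has no fixed point on $Z$, neither has $(\sigma,\iota)$. But if $\sigma y\neq y$ for some $y\in M$, then $(y,\sigma y)$ is such a fixed point. So $\sigma$ acts trivially on $M$. By \cite[Theorem 1.1]{LM}, for $g\geq3$ every non-trivial element of finite order other than a hyperelliptic involution normally generates $\Gamma_g$. Therefore the action is trivial.
\end{proof}

\begin{corollary}\label{homeo}
Let $M$ be a compact connected $n$-manifold, and let $g\geq6n$. Then every action of $\Gamma_g$ on $M$ by homeomorphisms homotopic to the identity is trivial. In the notation of the introduction, $g/6<n(g)\leq2g-1$.
\end{corollary}

\begin{proof}
The first assertion is a special case of Theorem \ref{actions}. The upper bound comes from the action of the connected group $\Sp_{2g}(\mathbb R)$ on the sphere of rays in $\mathbb R^{2g}$.
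\end{proof}

\begin{corollary}\label{betti}
Let $M$ be a connected $n$-manifold, and suppose that $g\geq6n$ and that $\dim H_i(M,\F_2)\leq\sqrt2\,g$ for all $i$. Then every action of $\Gamma_g$ on $M$ is trivial.
\end{corollary}

\begin{proof}
By \cite{KP}, for $g\geq3$ the smallest non-trivial quotient of $\Gamma_g$ is $\Sp_{2g}(\F_2)$. Its order is $2^{g^2}\prod_{i=1}^g(4^i-1)>2^{2g^2}$, whereas $|\GL_m(\F_2)|\leq2^{m^2}$. So the action on homology is trivial.
\end{proof}

\begin{corollary}\label{spheres}
Let $n\geq2$. If $g\geq3n$, every action of $\Gamma_g$ on an $\F_2$-acyclic $n$-manifold is trivial. If $g\geq3n+3$, the same holds for every closed $n$-manifold with the $\F_2$-homology of $S^n$.
\end{corollary}

\begin{proof}
By \eqref{pairs}, the space $Z$ has the cohomology of $S^{n-1}$ in the first case and of $S^n$ in the second. So in the proof of Theorem \ref{actions} we can take $d=n-1$, respectively $d=n$.
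\end{proof}

\appendix
\section{Fibrations with a gap in the cohomology of the fibre}\label{app}

For an action of an elementary abelian $2$-group on a finite complex, the support of the equivariant cohomology is the union of the linear subspaces spanned by the stabilizers \cite{Qui}. Here we prove a substitute for spaces that are only known to resemble a finite complex in a range of degrees. It is essential that the bound does not depend on the rank of the group. All coefficients are in $\F_2$.

\begin{proposition}\label{support}
For all positive integers $m$ and $d$ there is an integer $D(m,d)$ with the following property. Let $T\to BE$ be a fibration whose fibre $Z$ satisfies
$$
\sum_{i\leq d}\dim H^i(Z)=m,\qquad H^i(Z)=0\ \text{ for } d<i\leq2d.
$$
For $v\in E$, let $T_v\to B$ be the pull-back along the map defined by $v$. Then the set
$$
\Sigma:=\{v\in E\ |\ x^{d+1}\neq0\text{ in }H^*(T_v)\}
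$$
is invariant under translation by a subgroup of index at most $D(m,d)$.
\end{proposition}

\begin{proof}
We replace $Z$ by the weakly equivalent $E$-covering of $T$, so that $E$ acts on $Z$. Let $C^*$ be the complex of normalized singular cochains of $Z$, and consider its canonical truncations $K=\tau_{\leq d}C^*$ and $K'=\tau_{\leq2d}C^*$. By hypothesis the inclusion $K\subset K'$ is a quasi-isomorphism. Let $\eta:\F_2\to K$ be the unit. We put
$$
S:=H^*(BE),\qquad H:=\mathbb H^*(E,K),\qquad I:=\ker(\eta_*:S\to H),
$$
and we let $V(I)\subset E\otimes\overline{\F}_2$ be the zero locus of $I$. We regard classes in $S$ and in $H$ as morphisms in the derived category of $\F_2[E]$-modules.

\smallskip
\emph{Step 1: the locus $V(I)$ is the support of $H$.} The cup product restricts to an equivariant map $\mu:K\otimes K\to K'$, and $\mu\circ(\eta\otimes1)$ is the inclusion. For $u\in S$ and $y\in H$, the product $uy$ is therefore identified with $\mu\circ(\eta u\otimes y)$. This vanishes if $u\in I$. Hence $I$ is the annihilator of $H$.

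\smallskip
\emph{Step 2: the locus $V(I)$ is a union of linear subspaces defined over $\F_2$.} Let $W$ be the standard free resolution of $\F_2$ over $\F_2[\Z/2]$, placed in non-positive degrees. The cup-$i$ products form a natural equivariant chain map $W\otimes C^*\otimes C^*\to C^*$ (see \cite{May}). The subcomplex $W\otimes K\otimes K$ vanishes in degrees greater than $2d$, so it maps into $K'$. We obtain a morphism $\tilde\mu:K\otimes K\to K$ in the derived category of $\F_2[E\times\Z/2]$-modules. Here $\Z/2$ exchanges the factors of the source and acts trivially on the target. Naturality for the map from $Z$ to a point gives $\tilde\mu\circ(\eta\otimes\eta)=\eta$.

The tensor square preserves quasi-isomorphisms, so it defines a functor from the derived category of $\F_2[E]$ to that of $\F_2[E\times\Z/2]$. This functor is not additive, but it preserves zero objects and hence zero morphisms. It sends a class $u\in S$ of degree $j$ to the total power
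$$
u\otimes u=\sum_i\Sq^i(u)\,x^{j-i}\in S[x].
$$
If $\eta u=0$, then $\eta\circ(u\otimes u)=\tilde\mu\circ(\eta u\otimes\eta u)$ vanishes in $\mathbb H^*(E\times\Z/2,K)=H[x]$. So all the classes $\Sq^i(u)$ lie in $I$, and Proposition \ref{serre} applies.

\smallskip
\emph{Step 3: equations for $V(I)$.} Let $e_1,\ldots,e_s$ be a basis of $E$, with dual basis $x_1,\ldots,x_s$, and write $e_i$ also for the corresponding automorphism of $K$. The tensor product of the standard resolutions shows that the $S$-module $H$ is the cohomology of
$$
L:=S\otimes K,\qquad d_L=1\otimes d_K+\sum_i x_i\otimes(e_i-1)
$$
(\emph{cf.} \cite{Car}). Choose a contraction of $K$, as a complex of vector spaces, onto its cohomology, and apply the homological perturbation lemma to the second term of $d_L$. The resulting series are finite, because the homotopy lowers the degree in $K$ and the perturbation preserves it. So $L$ is $S$-linearly homotopy equivalent to $S\otimes H^*(K)$, with a differential $\partial$ that is an $m\times m$ matrix of forms of degree at most $d+1$.

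A point $\xi\in E\otimes\overline{\F}_2$ lies outside $\Supp H$ if and only if $\ker\partial(\xi)=\operatorname{im}\partial(\xi)$. To see this, localize at $\xi$ and divide successively by the members of a regular system of parameters. At each stage we have a finitely generated differential module $N$ and a parameter $z$ that is not a zero-divisor on it. The exact sequence
$$
H(N)\xrightarrow{\ z\ }H(N)\longrightarrow H(N/zN)\longrightarrow H(N)
$$
and Nakayama's lemma show that $H(N)=0$ if and only if $H(N/zN)=0$.

Since $\partial^2=0$, it follows that $V(I)$ is the locus where $\partial$ has rank less than $m/2$. It is cut out by the minors of size $\lceil m/2\rceil$. There are at most $4^m$ of these, and they have degree at most $m(d+1)$. By the theorems of Krull and B\'ezout \cite[Example 8.3.1]{Ful}, $V(I)$ has at most $(m(d+1))^{4^m}$ irreducible components, each of codimension at most $4^m$. By Step 2 these components are linear subspaces defined over $\F_2$. Their intersection has codimension bounded in terms of $m$ and $d$, and translation by its points preserves $V(I)$.

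\smallskip
\emph{Step 4: we have $\Sigma=V(I)\cap E$.} Both sets contain $0$. Given $v\neq0$, choose the basis with $e_1=v$, and let $L_v$, $H_v$ and $I_v\subset\F_2[x]$ be the objects defined as above for the subgroup $\langle v\rangle$. The fibres of $L$ and of $L_v$ at the point $v$ coincide: both are $K$ with the differential $d_K+e_1-1$. By Steps 1 and 3, $v\in V(I)$ if and only if $v\in V(I_v)$, that is, if and only if $I_v=0$.

The exact sequence $0\to L_v\xrightarrow{\,x\,}L_v\to K\to0$ shows that multiplication by $x$ is injective on $H_v$ in degrees greater than $d$. So $I_v=0$ if and only if $x^{d+1}$ has non-zero image in $H_v$. Finally, $C^*/K$ has no cohomology in degrees at most $2d$. Hence the map $H_v\to\mathbb H^*(\langle v\rangle,C^*)=H^*(T_v)$ is an isomorphism in these degrees, which include $d+1$. This proves Step 4, and with Step 3 it proves the proposition.
\end{proof}

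\end{document}
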